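\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[all,cmtip]{xy}
\usepackage{hyperref}

\newcommand{\IR}{\mathbb{R}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\Ext}{{\textstyle\bigwedge}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\covol}{\operatorname{covol}}
\newcommand{\Prob}{\operatorname{Prob}}
\newcommand{\ad}{\operatorname{ad}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{applC}{Application C}
\newtheorem*{applD}{Application D}
\newtheorem*{thmE}{Theorem E}
\theoremstyle{definition}
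\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Rough pairings on nilpotent groups and\\ bi-Lipschitz classes of lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that two cocompact lattices in the same connected Lie group need not be bi-Lipschitz equivalent. This answers a question of Burago and Kleiner. In every dimension at least nine we exhibit a nilpotent Lie group whose lattices are classified up to bi-Lipschitz equivalence by their covolume.

The proof rests on a new obstruction: the derivative at infinity of a polynomially decaying cocycle between nilpotent Lie groups commutes with all differentials of the weight spectral sequence.

We give applications to uniform Roe algebras, to orbit equivalence and to the quasi-isometry classification of nilpotent groups.

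\medskip\noindent
\textit{Mathematics Subject Classification.} Primary: 20F65; Secondary: 22E25, 17B56, 37A20.

\noindent
\textit{Keywords and phrases.} Nilpotent group, bi-Lipschitz equivalence, polynomial filling, uniform Roe algebra.
\end{abstract}

\tableofcontents

\section{Introduction}

Whyte \cite{whyte} used the uniformly finite homology of Block and Weinberger \cite{bw} to prove that quasi-isometric non-amenable groups are bi-Lipschitz equivalent. Amenable spaces behave differently: Burago--Kleiner \cite{bk98} and McMullen \cite{mcmullen} found separated nets in $\IR^2$ which are not bi-Lipschitz equivalent to $\IZ^2$. Burago and Kleiner \cite{bk02} then asked whether two cocompact lattices in the same connected Lie group are always bi-Lipschitz equivalent. The answer is positive if the group is non-amenable, and also if it has automorphisms which rescale the Haar measure by any given factor, as Carnot groups do.

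In general the answer is negative. Below, nilpotent Lie groups are connected and simply connected, and lattices carry word metrics.

\begin{thmA}
For every $n\ge 9$ there is a nilpotent Lie group $G$ of dimension $n$ which contains lattices, such that for any two lattices $\Gamma,\Lambda\subset G$ the following holds.
\begin{enumerate}
\item There is an injective Lipschitz map $\Gamma\to\Lambda$ if and only if $\covol\Gamma\ge\covol\Lambda$.
\item $\Gamma$ and $\Lambda$ are bi-Lipschitz equivalent if and only if $\covol\Gamma=\covol\Lambda$.
\end{enumerate}
There is also such a group of nilpotency class three, of dimension $15$.
\end{thmA}

In particular, $\Gamma$ admits no injective Lipschitz map into a proper subgroup of finite index. The examples are explicit. Those in the first series have a basis $X,Y_1,\dots,Y_{n-1}$ with
\[[X,Y_j]=Y_{j+1}\quad(j\ge1),\qquad [Y_1,Y_j]=Y_{j+3}+Y_{j+4}\quad(j\ge2).\]
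Class three is optimal, and there are no examples of dimension at most six (Remark~\ref{rem:positive}).

The first finitely generated groups which are quasi-isometric but not bi-Lipschitz equivalent were the lamplighter groups of Dymarz \cite{dymarz}. Dymarz--Peng--Taback \cite{dpt} gave examples of type $F_k$ for each finite $k$, and Genevois--Tessera \cite{gt} studied the phenomenon systematically. Nets in nilpotent groups are treated in \cite{dkll}. To our knowledge, Theorem A gives the first polycyclic examples.

A nilpotent Lie algebra $\fg$ degenerates, through a family $\fg_t$ of copies of itself, to its associated Carnot algebra $\fg_0$. Correspondingly, there is a \emph{weight spectral sequence} leading from $H^\ast(\fg_0)$ to $H^\ast(\fg)$. A quasi-isometry $G\to H$ gives rise to a bounded cocycle. Such a cocycle has a \emph{derivative at infinity} $A\colon\fg_0\to\fh_0$, and so does every cocycle with finite moments of all orders. We call the latter \emph{polynomially decaying}. Theorem A is deduced from the following restriction on $A$.

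\begin{thmB}
Let $A\colon\fg_0\to\fh_0$ be the derivative at infinity of a polynomially decaying cocycle between nilpotent Lie groups $G$ and $H$.

Then there are chain maps $\Psi_t\colon\Ext^\ast\fh_t^\ast\to\Ext^\ast\fg_t^\ast$, for $0<t\le1$, which converge to $A^\ast$ as $t\to0$. Consequently $A^\ast$ commutes with every differential of the weight spectral sequences.
\end{thmB}

Pansu \cite{pansu83,pansu89} proved that $\fg_0$ is a quasi-isometry invariant, and Austin \cite{austin} and Cantrell \cite{cantrell} extended this to integrable cocycles. Shalom \cite{shalom} proved the invariance of the Betti numbers and Sauer \cite{sauer} that of the real cohomology ring; see Gotfredsen--Kyed \cite{gk} for groups without lattices. These results concern the first and the last page of the spectral sequence separately. Theorem B ties them together. This matters because $\fg_0$ always has dilations, whereas a non-zero differential does not commute with them.

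The method resembles Engel's proof \cite[Sections 3.2 and 4]{engel} that rough cohomology pairs continuously with the $K$-theory of the uniform Roe algebra. He fills each coarse simplex by a genuine one whose size is polynomial in its diameter, passes to differential forms by a partition of unity as in Roe \cite{roe}, and averages. The polynomial bound makes the pairing continuous in polynomially weighted norms, so that it extends from finite propagation to polynomial decay. We follow him in allowing polynomial decay, and work at the scale $1/t$, through the composition
\begin{equation}\label{eq:diagram}
\xymatrix@C+1em{G_t\ar[r]^-{c_t}&\Prob(G_t)\ar[r]^{(F_t)_\ast}&\Prob(H_t)\ar[r]^-{\Delta_t}&H_t.}
\end{equation}
Here $c_t$ is a continuous partition of unity, $F_t$ is the rescaled cocycle, and $\Delta_t$ is a polynomial filling. Pulling back invariant forms and averaging gives $\Psi_t$. Averaging makes $\Psi_t$ an exact chain map, and continuity in the polynomially weighted norms lets us pass to the limit $t\to0$.

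The filling $\Delta_t$ is the centre of mass of Buser--Karcher \cite{buser}. Kleiner--M\"uller--Xie \cite{kmx} used it to mollify maps between Carnot groups and to compare ordinary and Pansu pullbacks. Averaging over an invariant measure on a space of maps is the approach of Shalom and Sauer.

We turn to applications. The \emph{scaling group} of Genevois--Tessera \cite{gt} consists of those $\kappa>0$ for which $\Gamma$ has a self-quasi-isometry that is $\kappa$-to-one up to boundary terms. For lattices in Carnot groups it is all of $\IR_{>0}$.

\begin{applC}
Let $\Gamma$ be a lattice in one of the groups of Theorem A.

Then the scaling group of $\Gamma$ is trivial, and the matrix algebras $M_k(C_u^\ast\Gamma)$, $k\ge1$, over the uniform Roe algebra are pairwise non-isomorphic.
\end{applC}

Any two lattices in nilpotent Lie groups of positive dimension are amenable and infinite, hence orbit equivalent by the Ornstein--Weiss theorem. Polynomial decay already restores rigidity.

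\begin{applD}
Let $\Gamma,\Lambda$ be lattices in one of the groups of Theorem A.

If they have orbit equivalent free probability measure preserving actions for which both orbit cocycles have finite moments of all orders, then $\covol\Gamma=\covol\Lambda$.
\end{applD}

It is conjectured that quasi-isometric nilpotent Lie groups are isomorphic; see \cite{cornulier_qi}. We do not settle this, but Theorem B confirms it in the following family.

\begin{thmE}
Let $G_\beta$ be the $24$-parameter family of nilpotent Lie groups of class three defined in Section~\ref{sec:three}. All its members have the same associated Carnot algebra.

Two members are quasi-isometric if and only if they are isomorphic. They fall into uncountably many quasi-isometry classes.
\end{thmE}

\section{Cocycles of polynomial decay}

This section fixes notation and constructs the derivative at infinity.

\subsection{Dilations and weights}

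We identify a nilpotent Lie group $G$ with its Lie algebra $\fg$ by the exponential map. So the identity is $0$, the inverse of $g$ is $-g$, and Lebesgue measure is a Haar measure. We fix a Euclidean norm $|\cdot|$ on $\fg$ and the corresponding left-invariant Riemannian distance $\operatorname{dist}$. Lattices in $G$ are cocompact, and their word metrics are bi-Lipschitz equivalent to $\operatorname{dist}$.

Write $\fg=V_1\oplus\dots\oplus V_s$, where $V_j\oplus\dots\oplus V_s$ is the $j$-th term of the lower central series. Let $\delta_t$ be multiplication by $t^j$ on $V_j$. It multiplies volumes by $t^Q$, where $Q=\sum j\dim V_j$. The bracket
\[[u,v]_t:=\delta_t[\delta_t^{-1}u,\delta_t^{-1}v]\]
is polynomial in $t$, so it defines Lie algebras $\fg_t$ and groups $G_t=(\fg,\ast_t)$ for all $t\in[0,1]$. For $t>0$ the map $\delta_t\colon G\to G_t$ is an isomorphism. The algebra $\fg_0$ is the associated Carnot algebra, and $V_1$ generates $G_0$ as a group.

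Put $\ell(g):=\max_j|g_j|^{1/j}$, so that $\ell(\delta_tg)=t\,\ell(g)$. By Guivarc'h \cite{guivarch},
\begin{equation}\label{eq:guivarch}
C^{-1}\ell(g)-C\le\operatorname{dist}(0,g)\le C\ell(g)+C.
\end{equation}
We use the same notation for a second group $H$ with $\fh=W_1\oplus\dots\oplus W_s$, where $s$ bounds both nilpotency classes.

Giving $V_j$ and $V_j^\ast$ the \emph{weight} $j$ grades $\Ext^\ast\fg$ and $\Ext^\ast\fg^\ast$. On both we let $\delta_t$ act by $t^w$ in weight $w$. An element has weight $\le w$, resp.\ $\ge w$, if all its homogeneous components do. Let
\[\partial(u_0\wedge\dots\wedge u_p):=\sum_{i<j}(-1)^{i+j}[u_i,u_j]\wedge u_0\wedge\cdots\widehat{u_i}\cdots\widehat{u_j}\cdots\wedge u_p.\]
Its transpose $d$ is the exterior derivative on left-invariant forms. For $t>0$ the corresponding operators of $\fg_t$ are
\begin{equation}\label{eq:dt}
\partial_t=\delta_t\,\partial\,\delta_t^{-1},\qquad d_t=\delta_t^{-1}\,d\,\delta_t.
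\end{equation}

\subsection{Cocycles}

\begin{defn}
A \emph{polynomially decaying cocycle} from $G$ to $H$ consists of a standard probability space $(\Omega,\mu)$ with an ergodic, measure preserving Borel right action of $G$, and a Borel map $\Omega\times G\to H$, $(x,g)\mapsto f_x(g)$, such that
\[f_x(gh)=f_x(g)f_{xg}(h)\]
for all $x,g,h$, and
\[\sup_{g\in K}\int_\Omega\operatorname{dist}(0,f_x(g))^p\,d\mu(x)<\infty\]
for all compact $K\subset G$ and all $p<\infty$. The same definition applies to cocycles between lattices.
\end{defn}

For $0<t\le1$ let $G_t$ act on $\Omega$ by $x\cdot_tg:=x\,\delta_t^{-1}(g)$, and put
\[F_{t,x}(g):=\delta_tf_x(\delta_t^{-1}g).\]
This is a cocycle from $G_t$ to $H_t$. We omit $x$ when we regard $F_t(g)$ as a random variable. Subdividing a geodesic, and using Minkowski's inequality and \eqref{eq:guivarch}, we get
\begin{equation}\label{eq:moments}
\big\|\ell(F_t(g))\big\|_{L^p}\le C_p\,(t+\ell(g))
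\end{equation}
with $C_p$ independent of $t$ and $g$. In particular, for fixed $g$, convergence of $F_t(g)$ in probability implies convergence in every $L^p$.

\subsection{The derivative at infinity}

The next result is a version of theorems of Austin \cite{austin} and Cantrell \cite{cantrell}. Under our moment assumption it has a short proof.

\begin{prop}\label{prop:derivative}
There is a weight preserving homomorphism $A\colon\fg_0\to\fh_0$ such that $F_t(g)\to A(g)$ in $L^p$ as $t\to0$, for all $g$ and all $p<\infty$.
\end{prop}

\begin{proof}
Let $a_x(g)$ be the $W_1$-component of $f_x(g)$. It is an additive cocycle. So its mean is a measurable homomorphism $G\to W_1$, and restricts to a linear map $A_1\colon V_1\to W_1$.

Fix $v\in V_1$. By the mean ergodic theorem $a(nv)/n$ has a limit in $L^2$. For $g\in G$ we have $g\cdot(nv)=(nv)\cdot g_n$ with $g_n=e^{-n\ad v}g$. The $V_j$-component of $g_n$ is $O(n^{j-1})$, so $\ell(g_n)=o(n)$. Divide the identity
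\[a_x(g)+a_{xg}(nv)=a_x(nv)+a_{x(nv)}(g_n)\]
by $n$ and use \eqref{eq:moments} with $t=1$. We find that the limit is $G$-invariant, hence equal to $A_1v$. So the $W_1$-component of $F_t(v)$ tends to $A_1v$ in every $L^p$.

To treat the other components, fix $N$ and write $F_t(v)=h_1\ast_t\dots\ast_th_N$, where each $h_i$ has the law of $F_t(v/N)$. By the previous paragraph in weight one, and by \eqref{eq:moments} in higher weights,
\[\limsup_{t\to0}\|h_i-A_1v/N\|_{L^s}\le CN^{-2},\qquad\limsup_{t\to0}\|h_i\|_{L^s}\le CN^{-1}.\]
The Baker--Campbell--Hausdorff formula expresses the product as a sum, over $k\le s$, of at most $N^k$ iterated brackets of $k$ of the $h_i$. Its coefficients are bounded independently of $N$. Replacing every $h_i$ by $A_1v/N$ turns the sum into $A_1v$. So H\"older's inequality gives
\[\limsup_{t\to0}\|F_t(v)-A_1v\|_{L^1}\le C'\sum_{k\le s}N^k\cdot N^{-2}\cdot N^{-(k-1)}=C's/N.\]
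Since $N$ is arbitrary, $F_t(v)\to A_1v$.

Write a general $g$ as $v_1\ast_0\dots\ast_0v_k$ with $v_i\in V_1$, and put $g_t:=v_1\ast_t\dots\ast_tv_k$. By the cocycle identity, $F_t(g_t)$ converges in probability to the constant $A(g):=A_1v_1\ast_0\dots\ast_0A_1v_k$. If $g_t'\to g$ is any other family, then $(-g_t)\ast_tg_t'\to0$. So $F_t(g_t')\to A(g)$ by \eqref{eq:moments}. In particular $F_t(g)\to A(g)$, and $A$ is well defined.

The cocycle identity now shows that $A$ is a homomorphism $G_0\to H_0$. It is continuous by \eqref{eq:moments}, hence linear. It maps $V_1$ to $W_1$, hence $V_j$ to $W_j$.
\end{proof}

We call $A$ the \emph{derivative at infinity} of the cocycle.

\section{Mapping cocycles to cohomology}

In this section we construct the maps in \eqref{eq:diagram} and prove Theorem B.

\subsection{Polynomial fillings}

Let $\Prob(H_t)$ be the set of probability measures on $\fh$ with finite moments up to degree $s$. It contains the convex hull of the point masses at the vertices of any coarse simplex. So the following map, which is taken from \cite{buser,kmx}, fills all coarse simplices at once.

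\begin{lem}\label{lem:filling}
For $t\in[0,1]$ and $\nu\in\Prob(H_t)$ there is a unique $h=\Delta_t(\nu)\in\fh$ with
\[\int(-h)\ast_tk\;d\nu(k)=0.\]
It is a polynomial in $t$ and in the moments of $\nu$ of degree at most $s$. The map $\Delta_t$ commutes with left translations of $H_t$, and it vanishes on measures invariant under $k\mapsto-k$.
\end{lem}

\begin{proof}
The $W_j$-component of $(-h)\ast_tk$ is $k_j-h_j+P_j$. Here $P_j$ is a polynomial in $t$ and in the components of $h$ and $k$ of weight less than $j$, of degree at most $s$ in $k$. So the equation determines $h_1,\dots,h_s$ recursively as polynomials in $t$ and the moments. The last two statements follow from uniqueness.
\end{proof}

\subsection{The averaged pullback}

Fix a smooth, even, compactly supported probability density $\rho$ on $\fg$. Let $c_t(g)$ be the probability measure $\rho((-g)\ast_tu)\,du$, and define
\[S_{t,x}(g):=\Delta_t\big((F_{t,x})_\ast c_t(g)\big).\]
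This makes sense on the set of $x$ for which $|f_x|^s$ is locally integrable. That set is conull, and it is $G$-invariant by the cocycle identity.

\begin{prop}\label{prop:chain}
Let $0<t\le1$ and let $\alpha$ be a left-invariant form on $H_t$. Then
\[\Psi_t\alpha:=\int_\Omega S_{t,x}^\ast\alpha\;d\mu(x)\]
is a left-invariant form on $G_t$, and $d_t\Psi_t=\Psi_td_t$. As linear maps $\Ext^\ast\fh^\ast\to\Ext^\ast\fg^\ast$, the $\Psi_t$ converge to $A^\ast$ as $t\to0$.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:filling}, $S_{t,x}(g)$ is a polynomial in $t$ and in the functions
\[m_\pi(t,x,g):=\int\pi(F_{t,x}(u))\,\rho((-g)\ast_tu)\,du,\]
where $\pi$ runs through the monomials of degree at most $s$. These are smooth in $g$. For $g$ in a compact set, each of their $g$-derivatives is bounded by a constant times
\[\int_K(1+|F_{t,x}(u)|)^s\,du,\]
where $K$ is compact. By \eqref{eq:moments} this function of $x$ lies in every $L^p$.

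The coefficients of $S_{t,x}^\ast\alpha$ are polynomials in $t$, the $m_\pi$ and their first derivatives. So $\Psi_t\alpha$ is a smooth form, and we may differentiate under the integral sign. This gives $d_t\Psi_t=\Psi_td_t$.

The cocycle identity and the equivariance of $c_t$ and $\Delta_t$ imply
\begin{equation}\label{eq:equivariance}
S_{t,x}(g\ast_tg')=F_{t,x}(g)\ast_tS_{t,\,x\cdot_tg}(g').
\end{equation}
Thus left translation by $g$ pulls $S_{t,x}^\ast\alpha$ back to $S_{t,\,x\cdot_tg}^\ast\alpha$. Since $\mu$ is invariant, $\Psi_t\alpha$ is left-invariant.

It remains to evaluate at $g=0$ and let $t\to0$. Use Proposition~\ref{prop:derivative}, the bound \eqref{eq:moments}, and dominated convergence in $u$. They show that the $m_\pi$ and their first derivatives converge in every $L^p(\mu)$ to the corresponding quantities for $t=0$ and the map $A$. By H\"older's inequality, polynomials in these quantities converge in $L^1(\mu)$. So $\Psi_t\alpha$ converges to $S^\ast\alpha$ at $0$, where
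\[S(g)=\Delta_0(A_\ast c_0(g))=A(g)\ast_0\Delta_0(A_\ast c_0(0))=A(g).\]
The last equality holds because $\rho$ is even and $A$ is linear.
\end{proof}

\subsection{The weight spectral sequence}

The following is the form in which we will apply Theorem B.

\begin{cor}\label{cor:pairing}
Let $r\ge0$. Let $\alpha\in\Ext^p\fh^\ast$ have weight $\le w$, with $d\alpha$ of weight $\le w-r$. Let $\sigma\in\Ext^{p+1}\fg$ have weight $\ge w-r$, with $\partial\sigma$ of weight $\ge w$.

Then $\langle d\alpha,A\sigma\rangle=\langle\alpha,A\,\partial\sigma\rangle$.
\end{cor}

\begin{proof}
Apply the identity $\langle\Psi_td_t\,\cdot\,,\cdot\,\rangle=\langle\Psi_t\,\cdot\,,\partial_t\,\cdot\,\rangle$ to $\delta_t^{-1}\alpha$ and $\delta_t\sigma$. By \eqref{eq:dt} it reads
\[\big\langle\Psi_t(t^{w-r}\delta_t^{-1}d\alpha),\,t^{r-w}\delta_t\sigma\big\rangle=\big\langle\Psi_t(t^{w}\delta_t^{-1}\alpha),\,t^{-w}\delta_t\partial\sigma\big\rangle.\]
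As $t\to0$, the two arguments on the left converge to the components of $d\alpha$ and $\sigma$ of weight $w-r$. The two on the right converge to the components of $\alpha$ and $\partial\sigma$ of weight $w$. Since $A$ preserves weights, these are the only components which contribute to the claimed identity.
\end{proof}

The weight spectral sequence is the one associated to the increasing filtration of $(\Ext^\ast\fg^\ast,d)$ by weight. Its zeroth page is the complex of $\fg_0$, and its $r$-th differential lowers weights by $r$. The forms $\alpha$ above represent the classes on the $r$-th page for $\fh$. The chains $\sigma$ represent the dual of the $r$-th page for $\fg$. So if $A^\ast$ induces a map of $r$-th pages, then Corollary~\ref{cor:pairing} says that this map commutes with the differentials, and it induces a map of the next pages. Together with Proposition~\ref{prop:chain}, this proves Theorem B.

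\section{Volume rigid groups}

We now look for groups whose differentials leave no room for a change of volume. Such groups can have only unimodular automorphisms. Nilpotent Lie algebras with that property go back to Dixmier--Lister \cite{dl}; see also \cite{cornulier_gradings}.

\begin{defn}
We call $G$ \emph{volume rigid} if $|\det A|=1$ for every invertible map $A$ which is the derivative at infinity of a polynomially decaying cocycle from $G$ to $G$.
\end{defn}

\subsection{Examples in every dimension at least nine}

Let $m=n-1\ge8$. Let $\fg$ have the basis $X,Y_1,\dots,Y_m$, where we put $Y_j=0$ for $j>m$. The non-zero brackets are
\begin{equation}\label{eq:filiform}
[X,Y_j]=Y_{j+1}\quad(j\ge1),\qquad[Y_1,Y_j]=Y_{j+3}+Y_{j+4}\quad(j\ge2).
\end{equation}
The span $\fa$ of the $Y_j$ with $j\ge2$ is an abelian ideal. It contains $[X,Y_1]$, and $\ad X$ and $\ad Y_1$ commute on it. So the Jacobi identity holds.

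The vector $X$ has weight $1$ and $Y_j$ has weight $j$. The Carnot algebra $\fg_0$ retains only the brackets $[X,Y_j]=Y_{j+1}$.

\begin{prop}\label{prop:filiform}
The group defined by \eqref{eq:filiform} is volume rigid.
\end{prop}

\begin{proof}
Let $A$ be an invertible derivative at infinity. In $\fg_0$, the line $\IR Y_1$ is the centralizer of $V_2$ in $V_1$. Therefore
\[AX=\lambda X+cY_1,\qquad AY_j=\lambda^{j-1}\nu\,Y_j\]
with $\lambda,\nu\ne0$. We will show $\lambda=\nu=1$.

Write $Y_{ijk}=Y_i\wedge Y_j\wedge Y_k$, and similarly for other degrees and for the dual basis $y_j$. Let $\fb$ be the span of all $Y_j$. Let $N$ be the derivation of $\Ext^\ast\fb$ with $NY_j=Y_{j+1}$. Let $M_k$ be the derivation of $\Ext^\ast\fa$ with $M_kY_j=Y_{j+k}$. Then
\begin{align*}
\partial(X\wedge e)&=-Ne-X\wedge\partial e&&\text{for }e\in\Ext^\ast\fb,\\
\partial(Y_1\wedge e)&=-M_3e-M_4e,\qquad\partial e=0&&\text{for }e\in\Ext^\ast\fa.
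\end{align*}
Consider the forms
\begin{align*}
\alpha_1&:=y_{18}-y_{27}+y_{36}-y_{45},\\
\alpha_2&:=y_{147}-2y_{156}-y_{237}+y_{246}-y_{345}
\end{align*}
of weights $9$ and $12$. Both are annihilated by the transpose of $N$, which is the derivation $y_j\mapsto y_{j-1}$ with $y_0=0$. So $d\alpha_i$ vanishes on $X\wedge\Ext^\ast\fb$ and on $\Ext^\ast\fa$. It remains to evaluate it on $Y_1\wedge\Ext^\ast\fa$.

For $\alpha_1$, the only terms of the right weight are
\[M_3Y_{24}=Y_{27}-Y_{45},\qquad M_4Y_{23}=Y_{27}-Y_{36}.\]
On these $\alpha_1$ takes the values $0$ and $-2$. For $\alpha_2$, the only term is
\[M_3Y_{234}=Y_{237}-Y_{246}+Y_{345},\]
on which $\alpha_2$ takes the value $-3$. Hence
\[d\alpha_1=2y_{123},\qquad d\alpha_2=3y_{1234}.\]

Put $\sigma_1:=Y_{123}+X\wedge(2Y_{34}-Y_{25})$. We have
\[N(2Y_{34}-Y_{25})=Y_{35}-Y_{26}=-M_3Y_{23},\]
so $\partial\sigma_1=Y_{36}-Y_{27}$. Corollary~\ref{cor:pairing} applies to $\alpha_1$ and $\sigma_1$ with $w=9$ and $r=3$. It gives
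\[2\lambda^3\nu^3=2\lambda^7\nu^2.\]

Put $\sigma_2:=Y_{1234}$. Then $\partial\sigma_2$ is $-M_3Y_{234}$ plus terms of weight $13$. Corollary~\ref{cor:pairing} applies to $\alpha_2$ and $\sigma_2$ with $w=12$ and $r=2$. It gives
\[3\lambda^6\nu^4=3\lambda^9\nu^3.\]
So $\lambda^4=\nu=\lambda^3$. Hence $\lambda=\nu=1$ and $A$ is unipotent.
\end{proof}

\subsection{Examples of class three}\label{sec:three}

For $i=1,2,3$ let $U_i=\IR^2$, and let $\ff_i=U_i\oplus\Ext^2U_i\oplus Z_i$ be the free nilpotent Lie algebra of class three on $U_i$. Its centre is $Z_i\cong U_i\otimes\Ext^2U_i$. Put $\fc:=\ff_1\times\ff_2\times\ff_3$.

Let $\beta$ be an alternating bilinear map $\fc\times\fc\to\fc$ which vanishes on $[\fc,\fc]\times\fc$ and on each $U_i\times U_i$, and which satisfies
\[\beta(U_i,U_j)\subset Z_k\qquad\text{for }\{i,j,k\}=\{1,2,3\}.\]
Such maps form a vector space of dimension $24$. Adding $\beta$ to the bracket of $\fc$ preserves the Jacobi identity, because the values of $\beta$ are central and lie in $[\fc,\fc]$. We get a $15$-dimensional Lie algebra $\fg_\beta$ of class three with Carnot algebra $\fc$. Let $G_\beta$ be its group.

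The vectors $v\in V_1$ with $\dim[v,V_1]\le1$ in $\fc$ form the union of the $U_i$. So every weight preserving automorphism of $\fc$ permutes the factors, and these automorphisms form a Lie group of dimension $12$.

\begin{prop}\label{prop:three}
Let $A$ be the derivative at infinity of a polynomially decaying cocycle from $G_\beta$ to $G_{\beta'}$, and assume that it is invertible.

Then $A\beta(u,v)=\beta'(Au,Av)$ for all $u,v$. In other words, $A$ is an isomorphism $\fg_\beta\to\fg_{\beta'}$.
\end{prop}

\begin{proof}
Let $u\in U_i$, $v\in U_j$ and $e\in U_k$ with $\{i,j,k\}=\{1,2,3\}$, and let $A\ff_k=\ff_l$. The chain $\sigma:=u\wedge v\wedge e$ has weight $3$, and
\[\partial\sigma=-\beta(u,v)\wedge e-\beta(v,e)\wedge u-\beta(e,u)\wedge v\]
has weight $4$.

Let $\hat\ff$ be the free nilpotent Lie algebra of class four on $U_l$. Let $\zeta$ be a linear form on $\hat\ff$ which vanishes in weights less than $4$. Then $\alpha:=\zeta([\cdot,\cdot]_{\hat\ff})$ is a $2$-cocycle of weight $4$ on $\ff_l$, and we pull it back to $\fc$. Its differential in $\fg_{\beta'}$ has weight $\le3$.

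Apply Corollary~\ref{cor:pairing} with $w=4$ and $r=1$. Since $\alpha$ only sees the factor $\ff_l$, we obtain
\[\zeta\big([z,Ae]_{\hat\ff}\big)=0\qquad\text{for }z:=A\beta(u,v)-\beta'(Au,Av)\in Z_l.\]
This holds for all $\zeta$ and $e$, so $z$ is central in $\hat\ff$. The centre of $\hat\ff$ is its part of weight $4$, whereas $z$ has weight $3$. Hence $z=0$.
\end{proof}

\begin{cor}\label{cor:three}
Suppose that on each $U_i\times U_j$ with $i<j$ we have
\[\beta(u,v)=\xi_1(u)\eta_1(v)z_1+\xi_2(u)\eta_2(v)z_2\]
for some bases $(\xi_1,\xi_2)$ of $U_i^\ast$, $(\eta_1,\eta_2)$ of $U_j^\ast$ and $(z_1,z_2)$ of $Z_k$. Then $G_\beta$ is volume rigid.
\end{cor}

\begin{proof}
An invertible derivative at infinity $A$ preserves $\beta$ by Proposition~\ref{prop:three}. It suffices to show that some power of $A$ has determinant $1$, so we may assume that $A$ preserves each factor.

For $\zeta\in Z_k^\ast$, the form $\zeta\circ\beta$ on $U_i\times U_j$ has rank one exactly on the two coordinate lines. After squaring $A$ we may assume that it preserves both lines. Then it is diagonal in the three given bases. With $D_i:=\det(A|U_i)$ we get $\det(A|Z_k)=D_iD_j$.

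On the other hand, $Z_k\cong U_k\otimes\Ext^2U_k$ gives $\det(A|Z_k)=D_k^3$. Multiplying over $k$ yields $(D_1D_2D_3)^2=(D_1D_2D_3)^3$. Hence $\det A=(D_1D_2D_3)^5=1$.
\end{proof}

\section{Lattices}

In this section we relate $\det A$ to covolumes, and then deduce the remaining results of the introduction.

\subsection{Counting preimages}

Let $\Gamma,\Lambda$ be lattices in a nilpotent Lie group $G$. For $E\subset\Lambda$ let $\partial E$ be the set of points outside $E$ which are adjacent to $E$ in a fixed Cayley graph. We say that $\varphi\colon\Gamma\to\Lambda$ is \emph{at most $\kappa$-to-one} with constant $C$ if
\begin{equation}\label{eq:kappa}
\#\varphi^{-1}(E)\le\kappa\,\#E+C\,\#\partial E\qquad\text{for all finite }E\subset\Lambda.
\end{equation}
An injective map satisfies this with $\kappa=1$ and $C=0$.

\begin{prop}\label{prop:volume}
Let $G$ be volume rigid. Suppose that there is a polynomially decaying cocycle $(\varphi_y)_{y\in\Omega_0}$ from $\Gamma$ to $\Lambda$ such that every $\varphi_y$ satisfies \eqref{eq:kappa}, with fixed $\kappa$ and $C$.

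Then $\covol\Lambda\le\kappa\covol\Gamma$.
\end{prop}

\begin{proof}
Let $D$ be a bounded Borel fundamental domain for $\Gamma$, and define $[g]\in\Gamma$ by $g\in[g]D$. On $\Omega:=\Omega_0\times D$, with the normalized product measure, consider the induced action and cocycle
\[(y,u)\,g:=\big(y[ug],\,[ug]^{-1}ug\big),\qquad f_{(y,u)}(g):=\varphi_y([ug]).\]
The induced action is ergodic and measure preserving. The cocycle decays polynomially, because $[ug]$ takes finitely many values as $g$ ranges over a compact set. Let $A$ be its derivative at infinity.

Let $B\subset\fg$ be a closed Euclidean ball, and let $O$ be a bounded, open, convex neighbourhood of $A(B)$. Put $E_t:=\Lambda\cap\delta_t^{-1}O$. For $x=(y,u)$ we have
\[\vol\{g:F_{t,x}(g)\in O\}=t^Q\covol\Gamma\cdot\#\varphi_y^{-1}(E_t).\]
For bounded $K\subset G$, the Euclidean diameter of $\delta_t(\lambda K)=\delta_t\lambda\ast_t\delta_tK$ tends to $0$, uniformly as long as $\delta_t\lambda$ stays bounded. Take for $K$ a bounded fundamental domain for $\Lambda$, together with its neighbours in the Cayley graph. Since the boundary of $O$ is a null set, we get
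\[t^Q\,\#E_t\to\frac{\vol O}{\covol\Lambda},\qquad t^Q\,\#\partial E_t\to0.\]

By Proposition~\ref{prop:derivative} and Fubini's theorem, the expectation of the volume of $\{g\in B:F_t(g)\in O\}$ tends to $\vol B$. So \eqref{eq:kappa} yields
\[\vol B\le\kappa\,\frac{\covol\Gamma}{\covol\Lambda}\,\vol O.\]
Shrinking $O$ to $A(B)$ gives $\covol\Lambda\le\kappa\,|\det A|\covol\Gamma$. In particular $A$ is invertible, so $|\det A|=1$.
\end{proof}

\begin{cor}\label{cor:lipschitz}
Let $G$ be volume rigid. If there is a Lipschitz map $\Gamma\to\Lambda$ which is at most $\kappa$-to-one, then $\covol\Lambda\le\kappa\covol\Gamma$.
\end{cor}

\begin{proof}
Let $\Omega_0$ be the set of maps $y\colon\Gamma\to\Lambda$ which preserve the identity and satisfy the same Lipschitz bound and the same inequality \eqref{eq:kappa} as the given map. It contains a left translate of the given map, and it is compact in the topology of pointwise convergence. The group $\Gamma$ acts on it continuously by
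\[(y\gamma)(\gamma'):=y(\gamma)^{-1}y(\gamma\gamma').\]
Since $\Gamma$ is amenable, there is an ergodic invariant probability measure. Apply Proposition~\ref{prop:volume} to the bounded cocycle $\varphi_y:=y$.
\end{proof}

\subsection{Proof of Theorem A}

Take for $G$ the group \eqref{eq:filiform}, or a group as in Corollary~\ref{cor:three} with rational bases. It has rational structure constants, so it contains lattices by Malcev's theorem. It is volume rigid. The two ``only if'' statements therefore follow from Corollary~\ref{cor:lipschitz} with $\kappa=1$.

The converse statements hold in every nilpotent Lie group, by a standard marriage argument. Let $D_\Gamma,D_\Lambda$ be bounded fundamental domains. Join $\gamma\in\Gamma$ to $\lambda\in\Lambda$ if $\gamma D_\Gamma$ meets $\lambda D_\Lambda$. This bipartite graph is locally finite. Comparing volumes, a finite set $E\subset\Gamma$ has at least $\#E\cdot\covol\Gamma/\covol\Lambda$ neighbours.

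If $\covol\Gamma\ge\covol\Lambda$, Hall's theorem gives an injection $\Gamma\to\Lambda$ along edges. If the covolumes agree, there are such injections in both directions, and the Schr\"oder--Bernstein argument gives a bijection along edges. These maps move points by a bounded distance in $G$. Since lattices are uniformly discrete, they are Lipschitz, resp.\ bi-Lipschitz. \qed

\begin{rem}\label{rem:positive}
Suppose that $\fg$ has an automorphism with $|\det|\ne1$. The automorphism group is real algebraic and has finitely many components, so every positive number is then the determinant of an automorphism. Automorphisms are bi-Lipschitz, so the marriage argument shows that all lattices in $G$ are bi-Lipschitz equivalent.

This applies if $\fg$ has a grading by positive integers. Such a grading exists in class at most two and in dimension at most six; see \cite{cornulier_gradings}.
\end{rem}

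\subsection{Applications}

\begin{proof}[Proof of Application C]
By definition \cite{gt}, $\kappa$ lies in the scaling group if there is a quasi-isometry $\varphi\colon\Gamma\to\Gamma$ with
\[\big|\#\varphi^{-1}(E)-\kappa\,\#E\big|\le C\,\#\partial E\]
for all finite $E$. These numbers form a subgroup of $\IR_{>0}$. Quasi-isometries of finitely generated groups are Lipschitz, so Corollary~\ref{cor:lipschitz} shows that every element of this subgroup is at least $1$. Hence it is trivial.

Choose a one-parameter subgroup of the centre of $G$ which meets $\Gamma$ in an infinite cyclic group $\IZ z$. The lattice $\Gamma_k$ generated by $\Gamma$ and $z/k$ contains $\Gamma$ with index $k$. It is bi-Lipschitz equivalent to $\Gamma\times\IZ/k$, so $C_u^\ast\Gamma_k\cong M_k(C_u^\ast\Gamma)$.

White--Willett \cite{ww} proved that if two bounded geometry metric spaces with property A have isomorphic uniform Roe algebras, then there is a bijective coarse equivalence between them. Amenable groups have property A, and a bijective coarse equivalence of finitely generated groups is bi-Lipschitz. The $\Gamma_k$ have distinct covolumes, so Theorem A finishes the proof.
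\end{proof}

\begin{proof}[Proof of Application D]
Almost every ergodic component inherits the countably many moment conditions, so we may assume ergodicity. Write the actions on the right and restrict to an invariant conull set on which they are free and have the same orbits. The orbit cocycle is defined by $y\gamma=y\,\varphi_y(\gamma)$, and every $\varphi_y\colon\Gamma\to\Lambda$ is a bijection. Proposition~\ref{prop:volume} gives $\covol\Lambda\le\covol\Gamma$. The reverse inequality follows by symmetry.
\end{proof}

\begin{proof}[Proof of Theorem E]
Let $f\colon G_\beta\to G_{\beta'}$ be a quasi-isometry, which we may take to be Borel. The maps $u\mapsto f(g)^{-1}f(gu)$ are bounded on compact sets, uniformly in $g$. So Lemma~\ref{lem:filling} shows, as in \eqref{eq:equivariance}, that the map $g\mapsto\Delta_1(f_\ast c_1(g))$ has bounded derivative and is at bounded distance from $f$. We may therefore assume that $f$ is Lipschitz and $f(0)=0$.

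Let $\Omega$ be the closure of the set of maps $u\mapsto f(g)^{-1}f(gu)$, $g\in G_\beta$, under locally uniform convergence. It is compact by the Arzel\`a--Ascoli theorem. As in Corollary~\ref{cor:lipschitz}, it carries an ergodic invariant measure and a bounded cocycle.

All maps in $\Omega$ are quasi-isometric embeddings with the same constants. So \eqref{eq:guivarch} gives $\ell(F_t(g))\ge c\,\ell(g)-Ct$ for some $c>0$. Hence the derivative at infinity $A$ is injective, and thus invertible. By Proposition~\ref{prop:three} it is an isomorphism $\fg_\beta\to\fg_{\beta'}$. Conversely, isomorphic groups are quasi-isometric.

The argument also shows that the quasi-isometry classes are the orbits of a $12$-dimensional Lie group on a $24$-dimensional vector space. Orbits are null sets, so there are uncountably many.
\end{proof}

\section{Final remarks and open questions}

We end with three problems which the results above leave open.

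\subsection{The smallest dimension}

By Theorem A and Remark~\ref{rem:positive}, the smallest dimension of a nilpotent counterexample is $7$, $8$ or $9$. Nilpotent Lie algebras with only unimodular automorphisms first occur in dimension seven.

\begin{question}
Is there a nilpotent Lie group of dimension seven with two lattices which are not bi-Lipschitz equivalent?
\end{question}

\subsection{An algebraic criterion}

Remark~\ref{rem:positive} gives a sufficient condition for all lattices to be bi-Lipschitz equivalent. By Proposition~\ref{prop:three} and Corollary~\ref{cor:lipschitz} it is also necessary for those groups $G_\beta$ which contain lattices.

\begin{question}
Is every nilpotent Lie group with only unimodular automorphisms volume rigid?
\end{question}

\subsection{Multiplicativity}

The maps $\Psi_t$ are exact chain maps, but they are multiplicative only in the limit. This is why Theorem B says nothing beyond the existence of $A$ when all higher differentials vanish, as they do for the two filiform algebras of dimension five. A positive answer to the next question would give the quasi-isometry classification of nilpotent Lie groups.

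\begin{question}
Is every invertible derivative at infinity of a polynomially decaying cocycle the associated graded map of an isomorphism $\fg\to\fh$?
\end{question}

\end{document}
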